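\documentclass[letterpaper]{amsart}

\usepackage{amssymb,bm,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Harm}{\mathrm{Harm}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Strength and degree of spherical designs]{The strength of a spherical design is asymptotically at most its degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delsarte, Goethals and Seidel (1977) proved that a spherical $t$-design with $s$ distances has $t\leqslant 2s$, and that it carries a $Q$-polynomial association scheme when $t\geqslant 2s-2$.
Tight designs of large strength were excluded by Bannai and Damerell (1979, 1980).
We prove that $t\leqslant s+500\log_3(4s)$ on every sphere other than the circle, and also in the projective spaces.
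Consequently, designs with $t\geqslant 2s-2$ have a bounded number of distances, and a $Q$-polynomial scheme with $d$ classes and first multiplicity at least three has strength at most $d+O(\log d)$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Bannai and Ito \cite{BI} conjectured that a primitive association scheme with sufficiently many classes is \emph{cometric} ($Q$-polynomial) if and only if it is \emph{metric} ($P$-polynomial).
Several basic properties of distance-regular graphs have since been established for cometric schemes.
These include the description of imprimitivity \cite{Suzuki,CS,TT}, finiteness for a given first multiplicity \cite{MW}, and log-concavity of the multiplicities \cite{GZ}.
The conjecture itself is open, and one difficulty is that cometric schemes also arise from design theory, where no graph is given.
Delsarte, Goethals and Seidel \cite{DGS} showed that a spherical $t$-design with $s$ distances satisfies $t\leqslant 2s$, and that it is a cometric scheme with $s$ classes as soon as $t\geqslant 2s-2$.
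Apart from the polygons, a scheme that is both metric and cometric has $t\leqslant 8$ \cite{Suda}; see also \cite{LMMST}.
Designs with $t\geqslant 2s-2$ and large $s$ would therefore be cometric schemes with many classes that are not metric.

Whether such designs exist is a natural question; the survey \cite{BB} gives examples and background.
The classical answer covers only the \emph{tight} designs, for which $t=2s$, or $t=2s-1$ and the design is antipodal.
Bannai and Damerell \cite{BD1,BD2} proved that these have $t\leqslant 11$ except on the circle, and Bannai and Hoggar \cite{BH} treated the projective spaces.
Their proofs rely on the distances being the zeros of an explicit polynomial, which is no longer the case when $t\leqslant 2s-2$.
For $t\geqslant 2s-2$ and $s\geqslant 3$, Boyvalenkov, Nozaki and Safaei \cite{BNS} proved that the inner products are rational, apart from the icosahedron, and there are bounds on the size of the design \cite{NS}.
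We know of no published bound on $s$ in this range that is independent of the dimension.

Here we show that, on all spheres but the circle and in all projective spaces of dimension at least two,
\begin{equation*}
	t\leqslant s+500\log_3(4s)
\end{equation*}
(Theorem \ref{main}).
Thus the inequality $t\leqslant 2s$ can be improved asymptotically by a factor of two, uniformly in the dimension.
In particular, the construction of \cite{DGS} cannot produce counterexamples to the conjecture of Bannai and Ito.

The proof has two parts.
First, the squared inner products are rational once $t\geqslant s+22$ and $t$ is large (Theorem \ref{rationality}).
Second, a quadrature formula for a Jacobi weight whose nodes lie in a fixed $p$-adic field can improve on interpolation only logarithmically (Theorem \ref{quadrature}).
Conjugating idempotents to prove rationality goes back to \cite{BD1,BD2}.
Arithmetic obstructions to nearly Gaussian formulas with rational nodes were studied by Sawa and Uchida \cite{SU}.
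We borrow from R\'edei \cite{Redei} the device of differentiating a lacunary polynomial, and from $p$-adic cohomology (cf.~\cite{Kedlaya}) the reduction of pole orders with a logarithmic loss of precision.
A similar logarithmic threshold occurs in the work of Arkhipov and Karatsuba \cite{AK} on $p$-adic power sums.

In \S\S\ref{sec: designs}, \ref{sec: cometric} we fix notation and state the results.
Rationality is the subject of \S\ref{sec: rationality}.
\S\ref{sec: gaps} contains a lemma on $p$-adic series, which is applied to quadrature formulas in \S\ref{sec: quadrature}.
The two parts are combined in \S\ref{sec: proof}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Designs}\label{sec: designs}

The material of this section is standard; see \cite{DGS,Hoggar,BB}.

Let $\mathbb{M}$ be a sphere $S^{m-1}$ with $m\geqslant 3$, a projective space of dimension at least two over $\mathbb{R}$, $\mathbb{C}$ or $\mathbb{H}$, or the Cayley plane.
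For $u,v\in\mathbb{M}$ put
\begin{equation*}
	y(u,v)=\sin^2\frac{\pi\,\mathrm{dist}(u,v)}{2\,\mathrm{diam}\,\mathbb{M}}.
\end{equation*}
On the sphere, $y(u,v)=\frac12(1-\langle u,v\rangle)$.
Let $a=\frac12\dim_{\mathbb{R}}\mathbb{M}$, and let $b=a,\frac12,1,2,4$ in the five respective cases.
Then $a\geqslant 1$ and $a\geqslant b$, with $a=b$ only for spheres.
For fixed $u$, the mean value of a polynomial $f$ in $y(u,\cdot)$ is $\Lambda(f)$, where $\Lambda$ is the linear functional with
\begin{equation}\label{moments}
	\Lambda(y^j)=\frac{(a)_j}{(a+b)_j},\qquad (a)_j=a(a+1)\cdots(a+j-1).
\end{equation}
The level sets $\{v:y(u,v)=c\}$ $(0<c<1)$ are connected.

Let $\Harm_j$ be the $j$th complex eigenspace of the Laplacian of $\mathbb{M}$, and let $\Pol_j=\Harm_0+\dots+\Harm_j$.
Then $\Pol_i\Pol_j\subseteq\Pol_{i+j}$.
The reproducing kernel of $\Harm_j$ is $G_j(y(u,v))$, where $G_j\in\mathbb{Q}[y]$ is a Jacobi polynomial of degree $j$.
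The multiples of $G_j(y(u,\cdot))$ are the only elements of $\Harm_j$ that are functions of $y(u,\cdot)$.
We have $\Lambda(G_iG_j)=\delta_{ij}h_j$, where
\begin{equation*}
	h_j=\dim\Harm_j=\frac{2j+a+b-1}{a+b-1}\cdot\frac{(a+b-1)_j(a)_j}{j!\,(b)_j}.
\end{equation*}
Since $a\geqslant 1$, the $h_j$ are strictly increasing.

Put $\varepsilon=2$ if $\mathbb{M}$ is a sphere, and $\varepsilon=1$ otherwise.
Then
\begin{equation}\label{linearization}
	\Lambda(G_j^2G_{\varepsilon})\ne 0\qquad(j\geqslant 1).
\end{equation}
For spheres this is a case of Dougall's linearization formula \cite[Lecture 5]{Askey}.
If $a>b$, then the three-term recurrence gives
\begin{equation*}
	\frac{\Lambda((1-2y)G_j^2)}{h_j}=\frac{(b-a)(a+b-2)}{(2j+a+b-2)(2j+a+b)}\ne\frac{b-a}{a+b}=\Lambda(1-2y),
\end{equation*}
which is \eqref{linearization}.

A finite set $X\subset\mathbb{M}$ with $|X|\geqslant 2$ is a $t$-\emph{design} if every element of $\Pol_t$ has the same mean on $X$ as on $\mathbb{M}$.
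The largest such $t$ is the \emph{strength} of $X$.
Let $y_0=0,y_1,\dots,y_s$ be the distinct values of $y$ on $X\times X$; the number $s$ is the \emph{degree} of $X$.
Let $A_l$ be the $01$-matrix of the relation $y(u,v)=y_l$ on $X$, and let $\bm{A}$ be the complex span of $A_0,\dots,A_s$.
(It need not be an algebra.)
Put
\begin{equation*}
	E_j=\frac{1}{|X|}\sum_{l=0}^sG_j(y_l)A_l\quad(j\geqslant 0),\qquad \omega(y)=\prod_{l=0}^s(y-y_l).
\end{equation*}

\begin{lem}\label{basic}
Let $X$ be a $t$-design of degree $s$. Then:
\begin{enumerate}
\item $t\leqslant 2s$, and $\Lambda(\omega r)=0$ for every polynomial $r$ with $\deg r\leqslant t-s-1$.
\item $E_iE_j=\delta_{ij}E_j$ if $i+j\leqslant t$.
\item If $2j\leqslant t$, then restriction to $X$ is injective on $\Pol_j$, and $E_j$ is the orthogonal projection onto the image of $\Harm_j$.
\item If $j\leqslant t-s$, then $\bm{A}E_j=\mathbb{C}E_j$. In particular, if $t\geqslant s$, then $A_l$ has a constant row sum $k_l>0$.
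\end{enumerate}
\end{lem}

\begin{proof}
For $u\in X$, every multiple of $\omega$ vanishes on $X$ when evaluated at $y(u,\cdot)$.
This gives (i), since $\omega^2/y$ has degree $2s+1$ and $\Lambda(\omega^2/y)>0$.
Parts (ii) and (iii) hold because the means over $X$ and over $\mathbb{M}$ agree on $\Pol_i\Pol_j$ for $i+j\leqslant t$.
By interpolation $E_0,\dots,E_s$ span $\bm{A}$, so (iv) follows from (ii).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cometric schemes and their strength}\label{sec: cometric}

We use the notation of \cite{TT} for a cometric scheme with $d$ classes.
Thus $m$ is the first multiplicity, $Q$ is the second eigenmatrix, and $a_i^*,b_i^*,c_i^*$ are the Krein parameters.
The numbers $Q_{01},\dots,Q_{d1}$ are distinct.
The normalized columns of the first primitive idempotent therefore form a subset of $S^{m-1}$ of degree $d$, with inner products $Q_{l1}/m$.
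The \emph{strength} of the scheme is the strength of this subset.
By \cite{Suda}, it is at least $2e$ if
\begin{equation}\label{Krein}
	a_i^*=0\quad(0\leqslant i<e),\qquad c_i^*=\frac{mi}{m+2i-2}\quad(1\leqslant i\leqslant e).
\end{equation}
In the other direction one has the following classical result.

\begin{thm}[\cite{DGS}; see also \cite{BB}]\label{DGS}
If $X$ is a spherical $t$-design of degree $s$ with $t\geqslant 2s-2$, then $A_0,\dots,A_s$ are the adjacency matrices of a cometric scheme with $s$ classes.
\end{thm}

Our main result is

\begin{thm}\label{main}
Every $t$-design of degree $s$ in $\mathbb{M}$ satisfies
\begin{equation*}
	t\leqslant s+500\log_3(4s).
\end{equation*}
\end{thm}

The circle has to be excluded, since the regular $(2s+1)$-gon has $t=2s$.
As $s-3>500\log_3(4s)$ for $s\geqslant 4500$, we obtain

\begin{cor}\label{corollary}
The following hold:
\begin{enumerate}
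\item A $t$-design of degree $s$ in $\mathbb{M}$ with $t\geqslant 2s-3$ has $s<4500$.
In particular, apart from the polygons, the schemes of Theorem \textup{\ref{DGS}} have fewer than $4500$ classes.
\item A cometric scheme with $d$ classes and $m>2$ has strength at most $d+500\log_3(4d)$.
Hence it cannot satisfy \eqref{Krein} with $2e>d+500\log_3(4d)$.
\end{enumerate}
\end{cor}

We have not tried to optimize the constants.
The method gives no information when $t\leqslant s$, so it does not decide whether the strength of cometric schemes with $m>2$ is bounded absolutely.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussions: rationality}\label{sec: rationality}

Throughout this section $X$ is a $t$-design of degree $s$ in $\mathbb{M}$, with
\begin{equation*}
	t\geqslant s+22,\qquad t\geqslant 264.
\end{equation*}
Fix an automorphism $\tau$ of the field $\mathbb{C}$, and apply it entrywise to $E_j$:
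\begin{equation*}
	F_j=E_j^{\tau}=\frac{1}{|X|}\sum_{l=0}^sG_j(y_l^{\tau})A_l\in\bm{A}.
\end{equation*}
For $j\leqslant 22$, Lemma \ref{basic} shows that $F_j$ is an idempotent of rank $h_j$ with $\bm{A}F_j=\mathbb{C}F_j$.

\begin{lem}\label{orthogonal}
Let $j\leqslant 22$ and $i\leqslant t/6$.
If $E_iF_j\ne 0$, then $i=j$ and $F_j=E_j$.
\end{lem}

\begin{proof}
The matrix $E_iF_j$ is a nonzero multiple of $F_j$, and $E_i$ is idempotent, so $E_iF_j=F_j$.
Fix $u\in X$ and write $\upsilon=y(u,\cdot)\in\Pol_1$.
Column $u$ of $F_j$ is then the restriction to $X$ of some $f\in\Harm_i$.
Since $F_j\in\bm{A}$, this restriction is a function of $\upsilon$.

Put $I=\lfloor t/2\rfloor$, and consider the functions
\begin{equation*}
	\upsilon^kf^l\in\Pol_I\qquad(0\leqslant l\leqslant 2,\ \ 0\leqslant k\leqslant I-li).
\end{equation*}
There are $3I+3-3i>t+1>s+1$ of them, and their restrictions to $X$ lie in the $(s+1)$-dimensional space of functions of $\upsilon$.
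Restriction is injective on $\Pol_I$.
Hence there are polynomials $r_0,r_1,r_2$, not all zero, such that
\begin{equation*}
	r_0(\upsilon)+r_1(\upsilon)f+r_2(\upsilon)f^2=0\quad\text{on }\mathbb{M}.
\end{equation*}
On all but finitely many level sets of $\upsilon$, the function $f$ thus takes at most two values, and is constant by connectedness.
By continuity, $f$ is a function of $\upsilon$ on all of $\mathbb{M}$, so it is a multiple of $G_i(\upsilon)$.

Since all $k_l$ are positive, an element of $\bm{A}$ is determined by its column $u$.
Therefore $F_j$ is a multiple of $E_i$.
Both are nonzero idempotents, so $F_j=E_i$.
Comparing ranks gives $h_j=h_i$, that is, $i=j$.
\end{proof}

\begin{thm}\label{rationality}
Let $X$ be a $t$-design of degree $s$ in $\mathbb{M}$ with $t\geqslant\max\{s+22,264\}$.
If $\mathbb{M}$ is a sphere, then the squares of the inner products in $X$ are rational.
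Otherwise the $y_l$ are rational.
\end{thm}

\begin{proof}
We first show that $F_j=E_j$ for some $j$ with $1\leqslant j\leqslant 22$.
If not, then by Lemma \ref{orthogonal} we have $E_iF_j=0$ for all $i\leqslant t/6$ and $j\leqslant 22$ except $i=j=0$.
Looking at a diagonal entry of these products, and using linearity, we find
\begin{equation*}
	\frac{1}{|X|}\sum_{l=0}^sk_l\,f(y_l)\,g(y_l^{\tau})=\Lambda(f)\Lambda(g)\qquad(\deg f\leqslant t/6,\ \ \deg g\leqslant 22).
\end{equation*}
Consider the vectors
\begin{equation*}
	\bigl(G_i(y_l)G_j(y_l^{\tau})\bigr)_{l=0}^s\in\mathbb{C}^{s+1}\qquad(0\leqslant i\leqslant t/12,\ \ 0\leqslant j\leqslant 11).
\end{equation*}
For the bilinear form with weights $k_l/|X|$, their Gram matrix is diagonal with entries $h_ih_j\ne 0$.
So they are linearly independent.
But there are $12(\lfloor t/12\rfloor+1)\geqslant t+1>s+1$ of them, a contradiction.

Take such a $j$, and write $G_j^2=\sum_{i\leqslant 2j}\gamma_iG_i$.
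By \eqref{linearization}, $\gamma_{\varepsilon}\ne 0$.
The matrix
\begin{equation*}
	C=\sum_{i\leqslant 2j}\gamma_iE_i
\end{equation*}
is $|X|$ times the entrywise square of $E_j$, so it is fixed by $\tau$.
Since $CE_{\varepsilon}=\gamma_{\varepsilon}E_{\varepsilon}\ne 0$, also $CF_{\varepsilon}\ne 0$.
Hence $E_iF_{\varepsilon}\ne 0$ for some $i\leqslant 44\leqslant t/6$, and Lemma \ref{orthogonal} gives $F_{\varepsilon}=E_{\varepsilon}$.

As $\tau$ was arbitrary, all the numbers $G_{\varepsilon}(y_l)$ are rational.
On the sphere $G_2$ is a multiple of $m(1-2y)^2-1$, and in the other cases $G_1$ is linear.
The result follows.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussions: gaps in $p$-adic series}\label{sec: gaps}

In this section and the next, $p$ is an odd prime and $K$ is a finite extension of $\mathbb{Q}_p$.
Its ring of integers is $\cO$, a uniformizer is $\varpi$, and the residue field has $q$ elements.
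The absolute value is normalized by $|p|=1/p$.
We fix positive integers $t$ and $N$ with
\begin{equation}\label{N and L}
	|\varpi|^N<1/t,\qquad\text{and put}\qquad L=(q+1)N.
\end{equation}
Note that $|j|\geqslant 1/t$ for all integers $j$ with $1\leqslant j\leqslant t$.

\begin{lem}\label{unit roots}
Let $P=\prod_{i=1}^D(1-\eta_iz)$, where $D\leqslant t$ and the $\eta_i$ are units of $\cO$.
Then for no $k$ with $1\leqslant k\leqslant D$ are the coefficients of $z^k,\dots,z^{k+(q-1)N-1}$ in $P$ all divisible by $\varpi^N$.
\end{lem}

\begin{proof}
All congruences are modulo $\varpi^N$.
Suppose that
\begin{equation*}
	P\equiv P_1+z^{k+(q-1)N}P_2,
\end{equation*}
where $P_1$ is the part of $P$ of degree less than $k$, and $P_2\in\cO[z]$.
Put $R=(1-z^{q-1})^N$.
Since $R(1/\eta_i)\equiv 0$, we have $R\equiv(1-\eta_iz)R_i$ with $R_i\in\cO[z]$ of degree less than $(q-1)N$.
With $\tilde{R}=-\sum_i\eta_iR_i$ it follows that
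\begin{equation*}
	RP'-\tilde{R}P\equiv 0.
\end{equation*}
The contribution of $P_1$ to the left-hand side has degree at most $k+(q-1)N-2$.
The contribution of the other summand is divisible by $z^{k+(q-1)N-1}$.
Hence $RP_1'-\tilde{R}P_1\equiv 0$ as well, and so $R(P_1'P-P_1P')\equiv 0$.

As $R$ and $P$ are units of $\cO[[z]]$, this says that $(P_1/P)'\equiv 0$.
Write $P_1/P=1+\sum_{j\geqslant 1}\gamma_jz^j$.
For $1\leqslant j\leqslant t$ we get $|j\gamma_j|\leqslant|\varpi|^N<|j|$, so $\gamma_j\in\varpi\cO$.
Thus $P_1$ and $P$ agree modulo $\varpi$.
This is impossible, because $\deg P_1<D$ and the leading coefficient of $P$ is a unit.
\end{proof}

Let $\xi_1,\dots,\xi_S\in\varpi\cO$ with $S\leqslant t$ and $|\xi_1|\geqslant\dots\geqslant|\xi_S|$.
Define
\begin{equation}\label{Newton}
	\cN(l)=|\xi_1\cdots\xi_l|\quad(1\leqslant l\leqslant S),\qquad \cN(l)=1\quad(l\leqslant 0),\qquad \cN(l)=0\quad(l>S).
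\end{equation}
Then $\cN(l+1)\leqslant|\varpi|\,\cN(l)$ for $l\geqslant 0$.
For $V\in\cO[[x]]$, write
\begin{equation*}
	V(x)\prod_{i=1}^S\Bigl(1-\frac{\xi_i}{x}\Bigr)=\sum_lc_lx^{-l}.
\end{equation*}
Clearly $|c_l|\leqslant\cN(l)$ for all $l$.
The next lemma says that the coefficients cannot stay far below this bound for long.

\begin{lem}\label{no gaps}
Suppose that $V$ is a unit of $\cO[[x]]$.
Let $J$ be a set of $L+1$ consecutive nonnegative integers on which $\cN$ is positive.
Then $|c_l|>|\varpi|^N\cN(l)$ for some $l\in J$.
\end{lem}

\begin{proof}
We may assume that $V(0)=1$ and that no $\xi_i$ is zero, so that $J\subseteq[0,S]$.
If $l=0$, $l=S$ or $|\xi_l|>|\xi_{l+1}|$, then the term $\pm\xi_1\cdots\xi_l$ of $c_l$ is strictly larger than all the others, and $|c_l|=\cN(l)$.
We may therefore assume that $J$ contains no such $l$.
Then there are integers $k_0<\min J$ and $k_1>\max J$, and an element $\gamma\in\varpi\cO$, such that $|\xi_i|=|\gamma|$ precisely for $k_0<i\leqslant k_1$.

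Substituting $x=\gamma/z$ we obtain
\begin{equation*}
	\sum_lc_l\gamma^{-l}z^l=Cz^{k_0}P(z)H(z),
\end{equation*}
where $C=\prod_{i\leqslant k_0}(-\xi_i/\gamma)$, $P(z)=\prod_{k_0<i\leqslant k_1}(1-\xi_iz/\gamma)$, and
\begin{equation*}
	H(z)=V\Bigl(\frac{\gamma}{z}\Bigr)\prod_{i\leqslant k_0}\Bigl(1-\frac{\gamma}{\xi_iz}\Bigr)\prod_{i>k_1}\Bigl(1-\frac{\xi_iz}{\gamma}\Bigr).
\end{equation*}
For $l\in J$ we have $\cN(l)=|C\gamma^l|$.
So if the lemma fails, then $PH$ has $L+1$ consecutive coefficients divisible by $\varpi^N$, with indices strictly between $0$ and $\deg P$.

Each factor of $H$ is a power series with constant term $1$ and coefficients in $\cO$, either in $\varpi z$ or in $\varpi/z$.
The same holds for the inverses of these factors.
Modulo $\varpi^N$, the series $H^{-1}$ thus involves only the powers $z^j$ with $-N<j<N$.
Hence $P=(PH)H^{-1}$ has $L+1-2(N-1)>(q-1)N$ consecutive coefficients divisible by $\varpi^N$, again with indices strictly between $0$ and $\deg P$.
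This contradicts Lemma \ref{unit roots}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussions: quadrature formulas}\label{sec: quadrature}

In this section $a,b$ are arbitrary positive rational numbers with denominators prime to $p$, and $\Lambda:K[y]\to K$ is defined by \eqref{moments}.

\begin{thm}\label{quadrature}
Let $\omega\in K[y]$ be a product of $S\geqslant 1$ linear factors over $K$.
Suppose that $\Lambda(\omega r)=0$ for all $r\in K[y]$ with $\deg r\leqslant n$, where $n\geqslant 0$.
Put $t=S+n$, and let $N$ satisfy \eqref{N and L}.
Then
\begin{equation*}
	n<(q+1)(q+16)N.
\end{equation*}
\end{thm}

The essential point is that the bound does not depend on $a$ and $b$.
The proof occupies the rest of this section.
We assume throughout that $n\geqslant(q+16)L$, and derive a contradiction.

Let $\cP'\subset\cO$ be a system of representatives of the residue field containing $0$ and $1$, and let $\cP=\cP'\cup\{\infty\}$.
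Put $x_{\alpha}=y-\alpha$ for $\alpha\in\cP'$, and $x_{\infty}=1/y$.
The rational functions with poles only in $\cP$ have the basis $1,x_{\alpha}^{-l}$ $(\alpha\in\cP,\ l\geqslant 1)$.
Let $\|f\|$ be the largest absolute value of a coefficient of $f$ in this basis.
Distinct elements of $\cP'$ differ by units.
Hence the $f$ with $\|f\|\leqslant 1$ form a ring, which is closed under $d/dy$, and their Laurent expansions in each $x_{\alpha}$ have coefficients in $\cO$.

At each root of $\omega$, exactly one $x_{\alpha}$ takes a value in $\varpi\cO$.
Let $\xi_{\alpha,1},\dots,\xi_{\alpha,S_{\alpha}}$ be the values of $x_{\alpha}$ that arise in this way, so that $\sum_{\alpha}S_{\alpha}=S$.
Let $\cN_{\alpha}$ be the corresponding function \eqref{Newton}, and put
\begin{equation*}
	g=\prod_{\alpha\in\cP}\prod_{i=1}^{S_{\alpha}}\Bigl(1-\frac{\xi_{\alpha,i}}{x_{\alpha}}\Bigr).
\end{equation*}
Then $g\prod_{\alpha\in\cP'}x_{\alpha}^{S_{\alpha}}$ is a nonzero scalar multiple of $\omega$.

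The following numbers will appear as denominators.
For $0\leqslant j<t$ let
\begin{equation*}
	\kappa_0(j)=a+j,\qquad\kappa_1(j)=b+j,\qquad\kappa_{\infty}(j)=t+a+b-1-j,
\end{equation*}
and let $\kappa_{\alpha}(j)=1+j$ for the other $\alpha\in\cP$.
They are positive rational numbers.
For each $\alpha$ there is at most one $j$ with $|\kappa_{\alpha}(j)|<1/t$, because two values of $\kappa_{\alpha}$ differ by an integer of size less than $t$.
Call it $j_{\alpha}$ if it exists; it can exist only for $\alpha\in\{0,1,\infty\}$.

We say that $\alpha$ is \emph{resonant} if $j_{\alpha}$ exists and $j_{\alpha}\leqslant S_{\alpha}+3L$.
For $\alpha\in\{0,1,\infty\}$, put $n_{\alpha}=6L$ if $\alpha$ is resonant, and $n_{\alpha}=3L$ if not.
For the remaining $q-2\geqslant 1$ points, choose integers $n_{\alpha}\geqslant L$ such that $\sum_{\alpha\in\cP}n_{\alpha}=n$.
This is possible since $n\geqslant 18L+(q-2)L$.
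Let $t_{\alpha}=S_{\alpha}+n_{\alpha}$, so that $\sum_{\alpha}t_{\alpha}=t$.
For resonant $\alpha$ put
\begin{equation*}
	l_{\alpha}=t_{\alpha}-j_{\alpha}\geqslant 3L.
\end{equation*}
By construction, for $2\leqslant l\leqslant t_{\alpha}$ we have
\begin{equation}\label{denominators}
	|\kappa_{\alpha}(t_{\alpha}-l)|\geqslant 1/t\quad\text{unless $\alpha$ is resonant and $l=l_{\alpha}$}.
\end{equation}

Let $\cH$ be the space of rational functions with poles only in $\cP$, of order at most $t_{\alpha}$ at $\alpha$.
Let $\cH_1$ be the subspace of those whose poles are simple.
Multiplication by $F=\prod_{\alpha\in\cP'}x_{\alpha}^{t_{\alpha}}$ maps $\cH$ onto the polynomials of degree at most $t$.
So
\begin{equation*}
	\lambda(f)=\Lambda(Ff)
\end{equation*}
is a nonzero functional on $\cH$.
The hypothesis on $\omega$ now reads
\begin{equation}\label{hypothesis}
	\lambda(g\rho)=0\quad\text{if $\rho$ has poles only in $\cP$, of order at most $n_{\alpha}$ at $\alpha$}.
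\end{equation}
Let $M$ be the maximum of $|\lambda(f)|$ over $f\in\cH_1$ with $\|f\|\leqslant 1$.

We expand the elements of $\cH$ against local forms of the Jacobi weight.
Put $e_0=t_0+a-1$ and $e_1=t_1+b-1$, and put $e_{\alpha}=t_{\alpha}$ for the other $\alpha\in\cP'$.
Define
\begin{equation*}
	U_{\alpha}=\prod_{\beta\in\cP'\setminus\{\alpha\}}\Bigl(1+\frac{x_{\alpha}}{\alpha-\beta}\Bigr)^{e_{\beta}}\quad(\alpha\in\cP'),\qquad U_{\infty}=\prod_{\beta\in\cP'}(1-\beta x_{\infty})^{e_{\beta}}.
\end{equation*}
Since the exponents lie in $\mathbb{Z}_p$, the binomial series give $U_{\alpha}\in 1+x_{\alpha}\cO[[x_{\alpha}]]$.
For $l\in\mathbb{Z}$, let $c_{\alpha,l}(f)$ be the coefficient of $x_{\alpha}^{-l}$ in $U_{\alpha}f$.
Then $|c_{\alpha,l}(f)|\leqslant\|f\|$.

\begin{lem}\label{reduction}
We have $M>0$.
Moreover, there are constants $B_{\alpha}\in K$ such that
\begin{equation*}
	\Bigl|\lambda(f)-\sum_{\alpha\ \mathrm{resonant}}B_{\alpha}\,c_{\alpha,l_{\alpha}}(f)\Bigr|\leqslant tM\|f\|\qquad(f\in\cH).
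\end{equation*}
\end{lem}

\begin{proof}
By \eqref{moments}, $\Lambda$ annihilates $y(1-y)r'+(a-(a+b)y)r$ for every polynomial $r$.
For $r=F\varphi/(y(1-y))$ this expression equals $F\,\nabla\varphi$, where
\begin{equation*}
	\nabla\varphi=\varphi'+\varphi\sum_{\beta\in\cP'}\frac{e_{\beta}}{y-\beta}.
\end{equation*}
Thus $\lambda(\nabla\varphi)=0$ whenever $r$ is a polynomial and $\nabla\varphi\in\cH$.
With derivatives taken in $y$, the local expansions satisfy
\begin{align*}
	U_{\alpha}\nabla\varphi&=(U_{\alpha}\varphi)'+e_{\alpha}U_{\alpha}\varphi/x_{\alpha}\qquad(\alpha\in\cP'),\\
	U_{\infty}\nabla\varphi&=(U_{\infty}\varphi)'+(t-t_{\infty}+a+b-2)\,U_{\infty}\varphi/y.
\end{align*}

For $l\geqslant 1$ let $f_{\alpha,l}$ be the principal part of $x_{\alpha}^{-l}/U_{\alpha}$.
Then $\|f_{\alpha,l}\|\leqslant 1$, the only pole of $f_{\alpha,l}$ is $\alpha$, and $U_{\alpha}f_{\alpha,l}-x_{\alpha}^{-l}$ is a power series in $x_{\alpha}$.
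Let $2\leqslant l\leqslant t_{\alpha}$.
Take $\varphi=f_{\alpha,l-1}$ if $\alpha\in\cP'$, and $\varphi=f_{\infty,l+1}$ if $\alpha=\infty$.
In both cases $r$ is a polynomial, and the formulas above show that
\begin{equation*}
	\nabla\varphi-\kappa_{\alpha}(t_{\alpha}-l)f_{\alpha,l}
\end{equation*}
has at most simple poles.
It has norm at most $1$, and $\lambda(\nabla\varphi)=0$.
Therefore
\begin{equation}\label{basis bound}
	|\lambda(f_{\alpha,l})|\leqslant M/|\kappa_{\alpha}(t_{\alpha}-l)|.
\end{equation}

Every $f\in\cH$ can be written as
\begin{equation*}
	f=f_1+\sum_{\alpha\in\cP}\sum_{l=2}^{t_{\alpha}}c_{\alpha,l}(f)f_{\alpha,l},\qquad f_1\in\cH_1,\quad\|f_1\|\leqslant\|f\|.
\end{equation*}
If $M=0$, then \eqref{basis bound} gives $\lambda=0$, which is false.
The second assertion follows from \eqref{denominators} and \eqref{basis bound}, with $B_{\alpha}=\lambda(f_{\alpha,l_{\alpha}})$.
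\end{proof}

We have no control over the size of the $B_{\alpha}$, since $a$, $b$ and $a+b$ may be $p$-adically very close to negative integers.
Instead we compare the resonant terms with $M$ and with each other.
Put
\begin{equation*}
	T=\max_{\alpha\ \mathrm{resonant}}|B_{\alpha}|\,\cN_{\alpha}(l_{\alpha}-L),
\end{equation*}
with $T=0$ if no point is resonant.
Observe that
\begin{equation}\label{local form}
	U_{\alpha}g=V_{\alpha}\prod_{i=1}^{S_{\alpha}}\Bigl(1-\frac{\xi_{\alpha,i}}{x_{\alpha}}\Bigr),\qquad\text{where $V_{\alpha}$ is a unit of $\cO[[x_{\alpha}]]$}.
\end{equation}
Consequently, if $\|\rho\|\leqslant 1$ and $\rho$ has a pole of order at most $L$ at a resonant point $\alpha$, then
\begin{equation}\label{resonant bound}
	|B_{\alpha}\,c_{\alpha,l_{\alpha}}(g\rho)|\leqslant|B_{\alpha}|\,\cN_{\alpha}(l_{\alpha}-L)\leqslant T.
\end{equation}

\begin{lem}\label{M at most T}
$M\leqslant T$.
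\end{lem}

\begin{proof}
Choose $f_1\in\cH_1$ with $\|f_1\|\leqslant 1$ and $|\lambda(f_1)|=M$.
Expand $1/g$ formally as a power series in the quantities $\xi_{\alpha,i}/x_{\alpha}$, and let $\tilde{g}$ be the sum of the terms of total degree less than $L$.
Then $\|g\tilde{g}-1\|\leqslant|\varpi|^L$.
The function $\rho=f_1\tilde{g}$ has norm at most $1$ and poles of order at most $L$.

Put $f=g\rho-f_1$, so that $\|f\|\leqslant|\varpi|^L$.
By \eqref{hypothesis}, $|\lambda(f)|=M$.
For resonant $\alpha$ we have $c_{\alpha,l_{\alpha}}(f)=c_{\alpha,l_{\alpha}}(g\rho)$, because $l_{\alpha}\geqslant 2$.
Lemma \ref{reduction} and \eqref{resonant bound} now give
\begin{equation*}
	M\leqslant\max\{T,\ tM|\varpi|^L\}.
\end{equation*}
Since $M>0$ and $t|\varpi|^L<1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{quadrature}}]
By Lemmas \ref{reduction} and \ref{M at most T} we have $T>0$.
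Choose a resonant point $\alpha$ at which $T$ is attained.
Then $B_{\alpha}\ne 0$ and $\cN_{\alpha}(l_{\alpha}-L)>0$.
Let $J$ be the set of integers $l$ with $l_{\alpha}-3L\leqslant l\leqslant l_{\alpha}-2L$.
These are $L+1$ consecutive nonnegative integers, and
\begin{equation*}
	0<\cN_{\alpha}(l_{\alpha}-L)\leqslant|\varpi|^L\cN_{\alpha}(l)\qquad(l\in J).
\end{equation*}

For $l\in J$ take $\rho=x_{\alpha}^{l-l_{\alpha}}$.
Its only pole is $\alpha$, of order at most $3L\leqslant n_{\alpha}$, so $\lambda(g\rho)=0$ by \eqref{hypothesis}.
Moreover $c_{\alpha,l_{\alpha}}(g\rho)=c_{\alpha,l}(g)$, and \eqref{resonant bound} applies at every other resonant point.
By Lemmas \ref{reduction} and \ref{M at most T},
\begin{equation*}
	|B_{\alpha}\,c_{\alpha,l}(g)|\leqslant\max\{tM,T\}\leqslant tT=t\,|B_{\alpha}|\,\cN_{\alpha}(l_{\alpha}-L).
\end{equation*}
Since $L\geqslant 2N$, we conclude from \eqref{N and L} that
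\begin{equation*}
	|c_{\alpha,l}(g)|\leqslant t|\varpi|^L\cN_{\alpha}(l)\leqslant|\varpi|^N\cN_{\alpha}(l)\qquad(l\in J).
\end{equation*}
In view of \eqref{local form}, this contradicts Lemma \ref{no gaps}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{main}}\label{sec: proof}

Let $X$ be a $t$-design of degree $s$ in $\mathbb{M}$.
Since $500\log_3(4s)>264$, we may assume that $t\geqslant\max\{s+22,264\}$.
By Theorem \ref{rationality}, the numbers $y_0,\dots,y_s$ lie in a field generated over $\mathbb{Q}$ by square roots of rational numbers.
This field embeds in
\begin{equation*}
	K=\mathbb{Q}_3\bigl(\sqrt{-1},\sqrt{3}\bigr),
\end{equation*}
because $-1$ and $3$ generate $\mathbb{Q}_3^{\times}$ modulo squares.
Here $q=9$ and $\varpi=\sqrt{3}$.

The polynomial $\omega=\prod_{l=0}^s(y-y_l)$ is thus a product of $S=s+1$ linear factors over $K$.
By Lemma \ref{basic}\,(i), $\Lambda(\omega y^j)=0$ for $0\leqslant j\leqslant n$, where $n=t-s-1$.
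These equations are preserved by the embedding, as the moments \eqref{moments} are rational.
The parameters $a,b$ lie in $\frac12\mathbb{Z}$, so Theorem \ref{quadrature} applies with $p=3$ and $N=\lfloor 2\log_3t\rfloor+1$.
It gives $t-s-1<250N$.
Using $t\leqslant 2s$ we arrive at
\begin{equation*}
	t\leqslant s+250N\leqslant s+500\log_3(2s)+250<s+500\log_3(4s).
\end{equation*}
This proves Theorem \ref{main}, and with it Corollary \ref{corollary}.

\end{document}
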